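\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\BE}{{\mathbb{E}}}
\newcommand{\BH}{{\mathbb{H}}}
\newcommand{\BP}{{\mathbb{P}}}
\newcommand{\BQ}{{\mathbb{Q}}}
\newcommand{\BR}{{\mathbb{R}}}
\newcommand{\BS}{{\mathbb{S}}}
\newcommand{\BZ}{{\mathbb{Z}}}
\newcommand{\CC}{{\mathcal{C}}}
\newcommand{\CD}{{\mathcal{D}}}
\newcommand{\CE}{{\mathcal{E}}}
\newcommand{\CF}{{\mathcal{F}}}
\newcommand{\CG}{{\mathcal{G}}}
\newcommand{\CN}{{\mathcal{N}}}
\newcommand{\dd}{{\rm d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{Long-range order for continuous spins in hyperbolic space}
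\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the spin $O(n)$ model on graphs quasi-isometric to hyperbolic space
$\BH^d$. Benjamini and Kozma showed that for $d=2$, $n\geq 2$ and free boundary
conditions, the pair correlations decay exponentially at all temperatures. They
conjectured that an ordered phase appears if the boundary is wired, and also, for
either boundary condition, if $d\geq 3$. We prove the conjecture for wired
boundary conditions, for all $n\geq 2$ and $d\geq 2$. In fact, we show that the
$O(n)$ symmetry is broken at low temperature on every nonamenable graph of bounded
degree. For free boundary conditions we prove the conjecture for the XY model
($n=2$) in all dimensions $d\geq 3$. No symmetry of the graph is assumed in either
result.
\end{abstract}

\section{Introduction}
The spin $O(n)$ model is the standard model of a ferromagnet with a continuous
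symmetry. It is called the XY model when $n=2$ and the Heisenberg model when $n=3$.
For $n\geq2$ it has no long-range order on $\BZ^2$ (see \cite{M_67}), while
Fr\"ohlich, Simon and Spencer \cite{FSS_76} proved that it orders at low
temperature on $\BZ^d$ for $d\geq 3$. Their proof uses reflection positivity, and so
depends on the symmetries of the lattice. More flexible methods exist for $n=2$
(see \cite{FS_82}, \cite{KK_86} and \cite{GS_22}). For general $n$, there is the
renormalization group analysis on $\BZ^d$ that begins with \cite{B_95}, and the
recursive analysis of Pemantle and Steif \cite{PS_99} on trees. Here we consider
graphs whose large scale geometry is hyperbolic. For the Heisenberg model on
hyperbolic tilings, an ordered phase was recently predicted from spin-wave theory
in \cite{HM_26}.

Let $G=(V,E)$ be an infinite connected graph of bounded degree, let
$\Lambda\subset V$ be finite and let $\beta>0$. A configuration assigns a spin
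$\sigma_v\in\BS^{n-1}\subset\BR^n$ to each $v\in\Lambda$. The measures of interest
have density proportional to
\begin{equation}\label{eqn:model}
\exp\Big(\beta\sum_{uv}\sigma_u\cdot\sigma_v\Big)
\end{equation}
with respect to the product of uniform measures. For the {\em free} measure
$\BP^{\rm f}_{\Lambda,\beta}$, the sum is over the edges with both endpoints in
$\Lambda$. For the {\em wired} measure $\BP^{\rm w}_{\Lambda,\beta}$, it is over the
edges with at least one endpoint in $\Lambda$, and every spin outside $\Lambda$
equals ${\bf e}=(0,\ldots,0,1)$. We write $\la\cdot\ra$, with the same indices, for
the expectations.

Benjamini and Kozma \cite{BK_16} proved that if $G$ is quasi-isometric to $\BH^2$
and $n\geq2$, then the free pair correlations decay exponentially for every
$\beta$. The reason is that the free effective resistance between two vertices
grows linearly with their distance. The wired resistance is bounded, and in $\BH^d$
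with $d\geq3$ both resistances are bounded. They conjectured that in these cases
the pair correlations undergo a phase transition for every $n$. Correlations decay
exponentially for small $\beta$ on any graph of bounded degree, so what has to be
shown is that they do not decay when $\beta$ is large.

We begin with wired boundary conditions, where the only property of $G$ that we
need is nonamenability. This means that for some $h>0$,
\begin{equation}\label{eqn:cheeger}
|\partial A|\geq h|A|\quad\textrm{for every finite }A\subset V,
\end{equation}
where $\partial A$ is the set of edges with exactly one endpoint in $A$.

\begin{theorem}\label{thm:wired}
Let $n\geq2$, and let $G$ have degrees at most $\Delta$ and satisfy
\eqref{eqn:cheeger}. For every $\epsilon>0$ there are $c>0$ and $\beta_0<\infty$,
depending only on $n,\Delta,h$ and $\epsilon$, such that
\[
\BP^{\rm w}_{\Lambda,\beta}(\sigma_x\cdot{\bf e}<1-\epsilon)\leq e^{-c\beta}
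\]
for all $\beta\geq\beta_0$, all finite $\Lambda$ and all $x\in\Lambda$. Consequently,
\[
\lim_{\beta\to\infty}\ \inf_\Lambda\ \inf_{x,y\in\Lambda}
\la\sigma_x\cdot\sigma_y\ra^{\rm w}_{\Lambda,\beta}=1.
\]
\end{theorem}

Every graph of bounded degree that is quasi-isometric to $\BH^d$, $d\geq2$, is
nonamenable. Theorem \ref{thm:wired} therefore settles the wired case of the
conjecture completely.

We turn to free boundary conditions. When $n=2$, the pair correlations increase to
a limit $\la\sigma_x\cdot\sigma_y\ra^{\rm f}_{\beta}$ as $\Lambda\uparrow V$, see
Section \ref{sec:XY}.

\begin{theorem}\label{thm:free}
Let $n=2$, and let $G$ be a graph of bounded degree which is quasi-isometric to
$\BH^d$ for some $d\geq3$. Then
\[
\lim_{\beta\to\infty}\ \inf_{x,y\in V}\la\sigma_x\cdot\sigma_y\ra^{\rm f}_{\beta}=1.
\]
\end{theorem}
\noindent
{\bf Remark:} We do not prove long-range order for free boundary conditions when
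$n\geq3$, so this part of the conjecture is left open. For such $n$ we prove only
the weaker statement that the sum of the free pair correlations diverges at low
temperature (Proposition \ref{prop:susceptibility}). This holds for $d=2$ as well,
where it answers another question in \cite{BK_16}.

\medskip

Let us compare the two theorems with what earlier methods give. When $n=2$,
correlations are monotone in the coupling constants by Ginibre's inequality
\cite{G_70}. A nonamenable graph contains a nonamenable tree \cite{BS_97}, and so
wired order for the XY model can be deduced from the results for trees. This
monotonicity is not available for general $n$, and the point of Theorem
\ref{thm:wired} is the non-abelian case $n\geq3$. Our proof is a Peierls argument.
Conditionally on all but two of the coordinates of the spins, one sees an XY model
with random couplings. A misaligned spin forces many spins of one of these XY
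models to be misaligned, even though they are tied to the boundary by trees of
strong couplings. We show that this is exponentially unlikely in the number of
trees, whatever the other couplings are.

In Theorem \ref{thm:free} the essential case is $d=3$. Trees do not help, since the
model on a tree never orders under free boundary conditions. For $d\geq4$ one could
use Ginibre's inequality to import Euclidean results through the horospheres, but
the horospheres of $\BH^3$ are planes, on which there is no order. We instead
compare with the Villain model and use that its vortices form small closed loops.

The paper is organized as follows. Section \ref{sec:models} fixes notation and lists
the known results that we use. Section \ref{sec:prelim} contains two estimates for
the XY model on an arbitrary finite graph. We prove Theorem \ref{thm:wired} in
Section \ref{sec:wired} and Theorem \ref{thm:free} in Section \ref{sec:free}.

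\section{Models and definitions}\label{sec:models}

\subsection{Graphs and trees}\label{sec:graphs}
A map $F$ between metric spaces is a {\em quasi-isometric embedding} if, for some
$C<\infty$ and all $u,v$,
\[
C^{-1}\dist(u,v)-C\leq\dist(F(u),F(v))\leq C\dist(u,v)+C.
\]
It is a {\em quasi-isometry} if in addition every point of the target is within
distance $C$ of the image. Graphs carry the graph metric.

Finite graphs may have multiple edges. For finite $\Lambda\subset V$, let $G_\Lambda$
be the graph obtained from $G$ by identifying $V\setminus\Lambda$ to a single vertex
$g$ and deleting loops. The wired measure is the model \eqref{eqn:model} on
$G_\Lambda$ with $\sigma_g={\bf e}$.

Consider any finite graph with a distinguished vertex $g$. An {\em $L$-tree} in this
graph consists of the following.
\begin{enumerate}
\item A finite rooted tree in which the root has one child, and every other node has
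two children or none. We call its edges {\em links}, and its nodes without children
{\em leaves}.
\item A vertex of the graph for each node, where all leaves are assigned $g$. The
vertex assigned to the root is the {\em base} of the $L$-tree.
\item For each link, a walk of length at most $L$ from the vertex of the parent to
the vertex of the child.
\end{enumerate}
A family of $L$-trees has {\em congestion} at most $M$ if its walks, taken together,
traverse each edge of the graph at most $M$ times. The bases of the trees in a
family need not be distinct.

\subsection{The XY and Villain models}\label{sec:XY}
The XY model on a finite graph, with couplings $J_e\geq0$, is the measure on angles
$\theta_v\in\BR/2\pi\BZ$ with density proportional to
$\exp(\sum_{uv}J_{uv}\cos(\theta_u-\theta_v))$. Ginibre's inequality \cite{G_70} says
that $\la\cos(\theta_x-\theta_y)\ra$ is non-decreasing in each $J_e$. In particular,
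this correlation does not decrease when edges are added or, by sending a coupling to
infinity, when vertices are identified.

The $O(n)$ model contains XY models, as has been exploited in for instance
\cite{PS_92} and \cite{AGS_25}. For $i\in\{1,\ldots,n-1\}$, write the coordinates
number $n$ and $i$ of the spin $\sigma_v$ as
\begin{equation}\label{eqn:polar}
(\sigma_v^n,\sigma_v^i)=r_v^i(\cos\theta_v^i,\sin\theta_v^i),\qquad r_v^i\geq0.
\end{equation}
Let $\CF_i$ be the $\sigma$-algebra generated by the other $n-2$ coordinates of all
the spins. It determines the radii $r^i_v$. Under the uniform measure on the sphere,
the angle is uniform and independent of the other coordinates. Hence, given $\CF_i$,
the angles $\theta^i$ form an XY model with couplings $\beta r_u^ir_v^i$. In the wired
case we have $r_g^i=1$ and $\theta_g^i=0$.

When all couplings equal $\beta$, the weight of an edge in the XY model is
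$e^{\beta\cos\theta}=\sum_{k\in\BZ}I_k(\beta)e^{ik\theta}$, where
$I_k=I_{-k}>0$ are the modified Bessel functions. The {\em Villain model} with
variance $t>0$ instead uses the weight
\begin{equation}\label{eqn:villain}
v_t(\theta):=\sum_{k\in\BZ}e^{-tk^2/2}e^{ik\theta}
=\sqrt{2\pi/t}\,\sum_{m\in\BZ}e^{-(\theta+2\pi m)^2/(2t)}.
\end{equation}
Integrating out the inner vertices of a path of $\ell$ edges of variance $t/\ell$
gives a single edge of variance $t$.

Fix an orientation of each edge, and let $\dive k(v)$ be the net outflow from $v$ of
a function $k$ on the edges. If $\widehat w(k)$ are the Fourier coefficients of
either weight, then integrating over the angles gives
\begin{equation}\label{eqn:dual}
\la\cos(\theta_x-\theta_y)\ra=\frac{Z({\bf 1}_x-{\bf 1}_y)}{Z(0)},\qquad
Z(D):=\sum_{k:\,\dive k=D}\ \prod_e\widehat w(k_e),
\end{equation}
where the sum is over integer-valued $k$.

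\subsection{The dodecahedral complex}\label{sec:dodeca}
The space $\BH^3$ is tiled by regular right-angled dodecahedra. Let $X$ be the dual
cell complex. Its vertices, edges, squares and cubes correspond to the cells,
pentagons, edges and vertices of the tiling, in this order. We denote the graph of
vertices and edges of $X$ by $\CD$. It is quasi-isometric to $\BH^3$.

Fix orientations. Real functions on the edges of $X$ are called $1$-forms, and real
functions on its squares are called $2$-forms. We write $(\cdot,\cdot)$ and
$\|\cdot\|$ for the $\ell^2$ inner product and norm, and we identify a path with the
$1$-form given by the unit flow along it. For a $1$-form $\eta$, let $d\eta(p)$ be the
oriented sum of $\eta$ around the square $p$, and let $d^*$ be the adjoint of $d$.
Each square has four edges and each edge lies in five squares, so that
\begin{equation}\label{eqn:dnorm}
\|d\eta\|^2\leq20\|\eta\|^2\quad\textrm{and}\quad\|d^*\alpha\|^2\leq20\|\alpha\|^2.
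\end{equation}
By duality, a $2$-form can be viewed as a flow on the edges of the tiling. A $1$-form
$\eta$ can be viewed as a linear combination of pentagons, and the flow $d\eta$ is
then its boundary. In particular, $d\eta$ is divergence free.

We use three standard facts, in which $C_0$ is an absolute constant.
\begin{itemize}
\item[(F1)] Every finitely supported $1$-form $f$ with $\dive f=0$ equals $d^*S$ for
a finitely supported $2$-form $S$. This holds because $X$ is simply connected.
\item[(F2)] Let the $2$-form $z$ be the unit flow around a cycle of at most $k$ edges
of the tiling, and let $p\in\supp z$. Then $z=d\phi$ for an integer-valued $1$-form
$\phi$ which satisfies $\sum_e|\phi(e)|\leq C_0k$ and is supported within distance
$C_0k$ of $p$. This is the linear isoperimetric inequality
\cite[Chapter III.H.2]{BH_99}, by which the cycle bounds a disc of $O(k)$ pentagons.
\item[(F3)] For all vertices $x,y$ of $\CD$, there is a finitely supported $1$-form $f$
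with $\dive f={\bf 1}_x-{\bf 1}_y$ and $\|f\|^2\leq C_0$. This is the boundedness of the
free resistance noted in \cite{BK_16}. Indeed, free and wired resistances agree on
graphs of bounded degree quasi-isometric to $\BH^3$ \cite[Chapter 9]{LP_16}, and the
wired ones are bounded by nonamenability.
\end{itemize}

\section{Preliminary results}\label{sec:prelim}
Here we prove the two estimates for the XY model on which the main theorems rest.
Neither of them involves any geometry.

The first one says that a spin which is joined to $g$ by an $L$-tree of strong
couplings is unlikely to be misaligned, and that these probabilities multiply.
Ginibre's inequality does not apply to the event in question. We use the directed
current expansion of the XY model (as in for instance \cite{EL_23}), together with an
average over random paths whose overlaps have exponential tails. The latter idea
comes from \cite{BPP_98}, and was applied to spin models in \cite{AMMSS_18} and
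\cite{GS_22}.

\begin{proposition}\label{prop:trees}
For all $L,M\geq1$ and $\delta\in(0,1]$, there are $c_1>0$ and $J_0<\infty$ with the
following property. Consider an XY model on a finite graph, with couplings
$J_e\geq0$ and with $\theta_g=0$. Let $T_1,\ldots,T_m$ be a family of $L$-trees with
congestion at most $M$ and with bases $u_1,\ldots,u_m$. If $J\geq J_0$, and
$J_e\geq J$ on every edge that the family traverses, then
\[
\BP(\cos\theta_{u_j}\leq1-\delta\textrm{ for }j=1,\ldots,m)\leq e^{-c_1Jm}.
\]
\end{proposition}
\begin{proof}
We will find $\lambda=\lambda(L,\delta)$ such that
\begin{equation}\label{eqn:product}
\Big\la\prod_{j=1}^m(2-\cos\theta_{u_j})\Big\ra\leq(1+\delta/2)^m
\end{equation}
for every family of $L$-trees that traverses each edge $e$ at most $J_e/(2\lambda)$
times. This suffices. Indeed, let $J_0=2\lambda M$ and
$k=\lfloor J/J_0\rfloor\geq J/(2J_0)$, and apply \eqref{eqn:product} to the family in
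which each tree is repeated $k$ times. By Markov's inequality, the probability in the
statement is at most $((1+\delta/2)/(1+\delta))^{km}$.

Call each individual traversal of an edge by the family a {\em step}. Thus different
links, and different trees, have no steps in common. For a step $s$ from $u$ to $v$,
put $z_s=e^{i(\theta_u-\theta_v)}$. By the assumption on the number of traversals,
\[
\sum_{uv}J_{uv}\cos(\theta_u-\theta_v)=\lambda\sum_s(z_s+\bar z_s)+H_0(\theta),
\]
where $H_0$ is again a sum of cosines with non-negative couplings. Let $Z$ be the
partition function. For non-negative integers $N=(N_s)$ and $N'=(N'_s)$, define
\[
\BQ(N,N'):=\frac1Z\prod_s\frac{\lambda^{N_s+N'_s}}{N_s!\,N'_s!}
\int\prod_sz_s^{N_s-N'_s}\,e^{H_0(\theta)}\,\dd\theta.
\]
These numbers sum to one, and expanding $e^{H_0}$ in a power series shows that they
are non-negative. So $\BQ$ is a probability measure. Write
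$(N)_k=N(N-1)\cdots(N-k+1)$. Since
$\sum_N(N)_k(\lambda z)^N/N!=(\lambda z)^ke^{\lambda z}$, we have
\begin{equation}\label{eqn:factorial}
\BE_\BQ\Big[\prod_s\frac{(N_s)_{k_s}(N'_s)_{k'_s}}{\lambda^{k_s+k'_s}}\Big]
=\Big\la\prod_sz_s^{k_s-k'_s}\Big\ra\leq1.
\end{equation}
Let $\BE_{\rm Po}$ be the expectation under which all the $N_s$ and $N'_s$ are
independent Poisson variables with mean $\lambda$. Under $\BE_{\rm Po}$, the left hand
side of \eqref{eqn:factorial} would equal one. Every power $N^k$ is a non-negative
combination of falling factorials, and therefore
\begin{equation}\label{eqn:poisson}
\BE_\BQ[F]\leq\BE_{\rm Po}[F]
\end{equation}
for every polynomial $F$ in $(N,N')$ with non-negative coefficients.

Let $\gamma$ be the random route from the root of $T_j$ to a leaf which chooses a
uniform child at each node. Averaging over $\gamma$ only, put
\[
a_j:=\BE_\gamma\Big[\prod_{s\in\gamma}\frac{N_s}{\lambda}\Big],\qquad
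b_j:=\BE_\gamma\Big[\prod_{s\in\gamma}\frac{N'_s}{\lambda}\Big].
\]
Every route leads from $u_j$ to $g$, so $\prod_{s\in\gamma}z_s=e^{i\theta_{u_j}}$. Hence
\eqref{eqn:factorial} gives, for all $\alpha_j,\alpha'_j\in\{0,1\}$,
\[
\BE_\BQ\Big[\prod_ja_j^{\alpha_j}b_j^{\alpha'_j}\Big]
=\Big\la\prod_je^{i(\alpha_j-\alpha'_j)\theta_{u_j}}\Big\ra.
\]
Note that the constant function is represented both by $1$ and by $a_jb_j$. Using
each representation once, we obtain
\begin{equation}\label{eqn:representation}
\Big\la\prod_j(2-\cos\theta_{u_j})\Big\ra=\BE_\BQ\Big[\prod_jP(a_j,b_j)\Big],
\qquad P(a,b):=1+ab-\frac{a+b}2.
\end{equation}

Next we bound $|P|$ by a polynomial with non-negative coefficients. Let
$\zeta=\delta/12$, and choose an integer $q\geq2$ with $(1+\zeta)^{q-2}\geq3/\zeta$. As
$P$ is affine in each variable, checking the corners shows that
$0\leq P\leq1+2\zeta$ on $[0,1+\zeta]^2$. If instead $\mu=\max(a,b)\geq1+\zeta$, then
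$|P(a,b)|\leq3\mu^2\leq\zeta\mu^q$. Thus
\[
|P(a,b)|\leq1+2\zeta+\zeta(a^q+b^q)\quad\textrm{for all }a,b\geq0.
\]
Different trees involve different steps, so \eqref{eqn:poisson} and
\eqref{eqn:representation} yield
\[
\Big\la\prod_j(2-\cos\theta_{u_j})\Big\ra
\leq\prod_j\big(1+2\zeta+2\zeta\,\BE_{\rm Po}[a_j^q]\big).
\]
To prove \eqref{eqn:product}, it remains to choose $\lambda$ so that
$\BE_{\rm Po}[a_j^q]\leq2$ for every $L$-tree.

Let $\kappa=\BE_{\rm Po}[(N_s/\lambda)^q]\geq1$, and note that $\kappa\to1$ as
$\lambda\to\infty$. Write $a_j^q$ as an average over $q$ independent routes. A step
used by at most one of them contributes a factor $1$ to the Poisson expectation, and
any other step contributes at most $\kappa$. The number of steps of the second kind is
at most $L\sum_{l<l'}Y_{ll'}$, where $Y_{ll'}$ is the number of links shared by routes
$l$ and $l'$. The probability that $Y_{ll'}\geq k$ is at most $2^{1-k}$. By H\"older's
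inequality,
\[
\BE_{\rm Po}[a_j^q]\leq\BE\big[\kappa^{Lq^2Y_{12}}\big]
\leq\sum_{k\geq1}2^{-k}\kappa^{Lq^2k},
\]
and this is at most $2$ once $\lambda$ is so large that $\kappa^{Lq^2}\leq4/3$.
\end{proof}

The second estimate bounds XY correlations from below by Villain correlations,
uniformly in the graph. Other relations between the two models are used in
\cite{AHPS_21} and \cite{DEG_26}. Our proof applies Ginibre's duplication of variables
to the representation \eqref{eqn:dual}.

\begin{lemma}\label{lemma:comparison}
For every $t>0$ there is $\beta_1(t)<\infty$ such that, for all $\beta\geq\beta_1(t)$
and all vertices $x,y$ of any finite graph,
\[
\la\cos(\theta_x-\theta_y)\ra^{\rm XY}_\beta\geq
\la\cos(\theta_x-\theta_y)\ra^{\rm Vil}_t.
\]
Here all couplings equal $\beta$ on the left, and all variances equal $t$ on the right.
\end{lemma}
\begin{proof}
Write $I_k=I_k(\beta)$. We first check that
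\begin{equation}\label{eqn:bessel}
-4/\beta\leq\log I_{k+1}-2\log I_k+\log I_{k-1}\leq0\quad\textrm{for all }k\in\BZ.
\end{equation}
The sequence $e^{-\beta}I_k$ is the law of the difference of two independent Poisson
variables. It is thus a convolution of log-concave sequences, which gives the upper
bound. So $\rho_k=I_{k+1}/I_k$ is non-increasing, and since $\rho_{-1}=1/\rho_0$, we
have $\rho_k\leq1$ for $k\geq0$. The recurrence $I_{k-1}-I_{k+1}=(2k/\beta)I_k$ reads
$1/\rho_{k-1}-\rho_k=2k/\beta$. Subtracting consecutive instances, we get
\[
\Big(\frac1{\rho_k}-\frac1{\rho_{k-1}}\Big)+(\rho_k-\rho_{k+1})=\frac2\beta,
\]
and hence $1/\rho_k-1/\rho_{k-1}\leq2/\beta$. For $k\geq1$ this gives
$\rho_{k-1}/\rho_k\leq1+2/\beta$, and for $k=0$ it gives
$\rho_{-1}/\rho_0=\rho_0^{-2}\leq(1+2/\beta)^2$. By symmetry in $k$, this proves
\eqref{eqn:bessel}.

Define a symmetric kernel on $\BZ$ by
\[
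K(a,b):=I_{(a+b)/2}\,e^{-t(a-b)^2/8}\quad\textrm{if }a-b\textrm{ is even},
\]
and $K(a,b):=0$ otherwise. We claim that $K$ is positive semi-definite for large
$\beta$. If $a-b=2j$, then \eqref{eqn:bessel} implies that
\[
e^{-tj^2/2}\leq\frac{K(a,b)}{\sqrt{I_aI_b}}\leq e^{-tj^2/2}e^{2j^2/\beta}.
\]
On each of the two parity classes, the left hand side is a convolution kernel with
symbol $v_t$. As an operator on $\ell^2$ it is bounded below by $\min v_t$, which is
positive by \eqref{eqn:villain}. The kernel in the middle differs from it by an
operator of norm at most $\sum_je^{-tj^2/2}(e^{2j^2/\beta}-1)$. This tends to zero as
$\beta\to\infty$, and the claim follows.

For such $\beta$, the tensor product of copies of $K$ over the edges is positive
semi-definite as well. Put
\[
B(D,D'):=\sum_{\dive a=D}\ \sum_{\dive b=D'}\ \prod_eK(a_e,b_e),
\]
and let $D={\bf 1}_x-{\bf 1}_y$. In \eqref{eqn:dual}, let $k$ be the summation variable
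for the XY model and $l$ the one for the Villain model. The substitution $a=k+l$,
$b=k-l$ gives
\[
Z^{\rm XY}(D)Z^{\rm Vil}(0)=B(D,D),\qquad Z^{\rm XY}(0)Z^{\rm Vil}(D)=B(D,-D).
\]
The Cauchy--Schwarz inequality, applied to finite truncations of the sums, shows that
$B(D,-D)^2\leq B(D,D)B(-D,-D)=B(D,D)^2$. This is the desired inequality.
\end{proof}

\section{Proof of Theorem \ref{thm:wired}}\label{sec:wired}
Throughout this section we fix $\Lambda$, work in $G_\Lambda$ and write $\BP$ for the
wired measure. The proof has a probabilistic part and a deterministic part, which we
treat in separate subsections.

\subsection{The Peierls argument}
We first describe the idea. Let $W$ be the set of vertices whose spins are not close
to ${\bf e}$. Outside $W$, all the XY models of Section \ref{sec:XY} have strong
couplings, while every vertex of $W$ is misaligned in at least one of them. Trees that
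start in $W$ and never return to it are therefore costly by Proposition
\ref{prop:trees}. There are far too many possible trees for a union bound. However,
the existence of trees with strong couplings is decided by the variables on which we
condition, and so we only need to sum over their bases. The next lemma confines the
bases to a connected set that is not much larger than the number of trees.

\begin{lemma}\label{lemma:geometry}
Let $M=\lceil2/h\rceil$ and $L=2M\Delta$. Whenever $x\in W\subset\Lambda$, there are a
connected set $A\subset\Lambda$ containing $x$ and a family of at least $h|A|/\Delta$
$L$-trees in $G_\Lambda$ with the following properties. The congestion is at most $M$,
all the bases lie in $A\cap W$, and the walks of a tree visit no vertex of $W$ other
than its base.
\end{lemma}

We deduce the theorem now, and prove the lemma in Section \ref{sec:construction}.

\begin{proof}[Proof of Theorem \ref{thm:wired} from Lemma \ref{lemma:geometry}]
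We may assume that $\epsilon\leq1/2$. Put
\[
W:=\{v\in\Lambda:\sigma_v^n<1-\epsilon\},\qquad
r_0:=\frac1{2\sqrt n},\qquad\delta:=\frac{\epsilon}{2n},
\]
and recall the notation \eqref{eqn:polar}. If $v\notin W$, then $r_v^i\geq1/2\geq r_0$
for every $i$. We claim that each $u\in W$ has an index $i$ such that
\begin{equation}\label{eqn:type}
r_u^i\geq r_0\quad\textrm{and}\quad\cos\theta_u^i\leq1-\delta.
\end{equation}
To see this, choose $i\leq n-1$ to maximize $|\sigma_u^i|$. Then
$(\sigma_u^i)^2\geq(1-(\sigma_u^n)^2)/n$, so that $(r_u^i)^2\geq1/n$. If
$\sigma_u^n\leq0$, then $\cos\theta_u^i\leq0$. Otherwise
$\sin^2\theta_u^i\geq(\sigma_u^i)^2\geq\epsilon/n$, and \eqref{eqn:type} holds in this
case too.

For $S\subset\Lambda$ and $m\geq1$, let $\CE(i,S,m)$ be the event that there exists a
family of $m$ $L$-trees, with congestion at most $M$ and bases in $S$, whose walks only
visit vertices $v$ with $r_v^i\geq r_0$. This event belongs to $\CF_i$. When it occurs,
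the conditional couplings on the edges of such a family are at least
$\beta r_0^2=\beta/(4n)$. Applying Proposition \ref{prop:trees} conditionally on
$\CF_i$, we find that for $\beta\geq4nJ_0$,
\begin{equation}\label{eqn:conditional}
\BP\big(\CE(i,S,m)\cap\{\cos\theta_u^i\leq1-\delta\textrm{ for all }u\in S\}\big)
\leq e^{-c_1\beta m/(4n)}.
\end{equation}

Suppose that $x\in W$. Take the set $A$ and the trees from Lemma \ref{lemma:geometry},
and let $k=|A|$. By the pigeonhole principle, we can select
$m_k:=\lceil hk/(n\Delta)\rceil$ of the trees whose bases satisfy \eqref{eqn:type} with
the same index $i$. Let $S\subset A$ be the set of these bases. Apart from its base,
each tree stays outside $W$. Hence the event in \eqref{eqn:conditional} occurs for this
$i$ and $S$, with $m=m_k$.

There are at most $\Delta^{2k}$ connected sets of $k$ vertices containing $x$, and each
has $2^k$ subsets. With $c_2=c_1h/(4n^2\Delta)$, we conclude that
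\[
\BP(x\in W)\leq n\sum_{k\geq1}\big(2\Delta^2e^{-c_2\beta}\big)^k\leq e^{-c_2\beta/2}
\]
when $\beta$ is large in terms of $n,\Delta,h$ and $\epsilon$. This is the first
statement of the theorem. The second follows, because
$\sigma_x\cdot\sigma_y\geq1-4\epsilon$ when $x,y\notin W$.
\end{proof}

\subsection{Construction of the trees}\label{sec:construction}
Nothing is known about the set $W$, which may block most routes to $g$. We therefore
begin by enclosing $W$ in a set with minimal boundary, and by discarding the components
of this set that do not contain $x$. The remaining graph still expands. It thus carries
a bounded flow to $g$ with a source at every vertex, and we assemble the trees from the
paths of this flow. Flows were used to find trees in nonamenable graphs in
\cite{BS_97}.

\begin{proof}[Proof of Lemma \ref{lemma:geometry}]
Among all sets $H$ with $W\subset H\subset\Lambda$, choose one that minimizes
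$|\partial H|$. Let $A$ be the connected component of $H$ that contains $x$, and put
$W_0=A\cap W$ and $H'=H\setminus A$. No edge joins $A$ to $H'$. Comparing $H$ with
$W_0\cup H'$ therefore gives $|\partial A|\leq|\partial W_0|$, and so by
\eqref{eqn:cheeger},
\begin{equation}\label{eqn:density}
h|A|\leq\Delta|W_0|.
\end{equation}

Let $G'$ be the graph obtained from $G_\Lambda$ by deleting the vertices of $H'$, and
let $\partial'$ denote the edge boundary in $G'$. Consider $B\subset\Lambda\setminus H'$,
and put $B_1=B\setminus A$. Write $e(\cdot,\cdot)$ for the number of edges between two
disjoint sets. Since $|\partial(H\cup B_1)|\geq|\partial H|$, we have
\[
e(B,H')=e(B_1,H')\leq e(B_1,H)\leq e\big(B_1,(H\cup B_1)^c\big)\leq|\partial'B|.
\]
It follows that $h|B|\leq|\partial B|=|\partial'B|+e(B,H')\leq2|\partial'B|$, and hence
\begin{equation}\label{eqn:cut}
|B|\leq M|\partial'B|\quad\textrm{for all }B\subset\Lambda\setminus H'.
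\end{equation}

By \eqref{eqn:cut} and the max-flow min-cut theorem, $G'$ carries an integer flow of
size at most $M$ on each edge, with net outflow one at every vertex other than $g$.
Identify $W_0$ to a single vertex $w$, and then remove directed cycles from the flow
until none remain. The resulting acyclic flow is a sum of directed self-avoiding paths
that end at $g$. Of these, $|W_0|$ start at $w$, and exactly one, which we call $P_v$,
starts at each $v\in\Lambda\setminus(H'\cup W_0)$. Each edge lies on at most $M$ of the
paths, so each such $v$ lies on at most $K:=M\Delta$ of them.

Call a vertex {\em reachable} if it is the end of a directed path of positive length
from $w$ along the flow. As the flow is acyclic, $w$ is not reachable. We keep only the
paths that start at $w$ or at a reachable vertex. All their inner vertices are
reachable, and so lie outside $W_0\cup H'\supset W$.

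Divide the inner vertices of each of these paths, in order, into {\em blocks} of $K$
consecutive vertices, leaving fewer than $K$ vertices over at the end. A vertex belongs
to at most $K$ blocks, so any $j$ blocks together contain at least $j$ vertices. By
Hall's marriage theorem, we can choose a representative vertex in each block so that no
vertex represents two blocks.

We now grow a tree from each path that starts at $w$. Follow the path, and branch on
reaching the representative $v$ of one of its blocks. One branch continues along the
current path and the other follows $P_v$, and both are continued by the same rule until
they reach $g$. The procedure ends, since the flow is acyclic and the graph is finite.
The links are the pieces into which the representatives cut the paths, and they have
length at most $2K=L$.

A path $P_v$ can be attached only at the unique block that $v$ represents, and the paths
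from $w$ are never attached to anything. Thus each path is used at most once in the
whole family, and the congestion is at most $M$. After undoing the identification of
$W_0$, we have $|W_0|$ $L$-trees which are based in $W_0$ and otherwise avoid $W$. By
\eqref{eqn:density}, this proves the lemma.
\end{proof}
\noindent
{\bf Remark:} Only lower bounds on the couplings were used. Theorem \ref{thm:wired}
therefore holds, with the same constants, for arbitrary couplings $J_e\geq\beta$ on the
edges of $G$. It also shows that for large $\beta$, every subsequential limit of the
wired measures is a magnetized Gibbs measure. Rotating such a limit produces a continuum
of distinct Gibbs measures.

\section{Proof of Theorem \ref{thm:free}}\label{sec:free}
We first reduce the theorem to a statement about the Villain model on the graph $\CD$ of
Section \ref{sec:dodeca}, and then prove that statement. The last subsection concerns
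general $n$.

\subsection{Reduction to the Villain model on $\CD$}
\begin{proposition}\label{prop:villain}
There are $t_0>0$ and $C_1<\infty$ such that the following holds for all $t\leq t_0$ and
all vertices $x,y$ of $\CD$. If $\CD_R$ is the subgraph induced by the ball of radius $R$
around $x$, then
\[
\liminf_{R\to\infty}\la\cos(\theta_x-\theta_y)\ra^{\rm Vil}_{\CD_R,t}\geq1-C_1t.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:free} from Proposition \ref{prop:villain}]
Fix a quasi-isometry $F:\BH^d\to V$, and let $x,y\in V$ be distinct. In this proof, a
quantity is called bounded if it has a bound that does not depend on $x$ and $y$. Choose
two points of $\BH^d$ whose images are at bounded distance from $x$ and from $y$. They
lie in a totally geodesic copy of $\BH^3$, in which we place the tiling. Restrict $F$ to
the centers of the cells, and change it by a bounded amount at two of the centers. This
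gives a quasi-isometric embedding $\psi$ of $\CD$ into $G$, with a bounded constant, such
that $\psi(x')=x$ and $\psi(y')=y$ for some vertices $x',y'$.

For each edge $uv$ of $\CD$, choose a shortest path from $\psi(u)$ to $\psi(v)$. These
paths have length at most some bounded integer $\ell\geq1$. The vertices that $\psi$ maps
to within distance $\ell$ of a given edge of $G$ form a set of bounded diameter. Hence
each edge of $G$ lies on at most $M$ of the paths, where $M$ is bounded.

Let $\CD_R$ be centered at $x'$, and let $\widetilde\CD_R$ be obtained by subdividing each
of its edges into $\ell$ edges. Extend $\psi$ to $\widetilde\CD_R$ along the chosen paths,
mapping surplus edges to single vertices. Consider the XY model on $\widetilde\CD_R$ with
couplings $\beta/M$. If we identify vertices with the same image, we get an XY model on a
finite subgraph of $G$ with all couplings at most $\beta$. By Ginibre's inequality and
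Lemma \ref{lemma:comparison}, we have for $\beta\geq M\beta_1(t/\ell)$ that
\begin{align*}
\la\sigma_x\cdot\sigma_y\ra^{\rm f}_\beta
&\geq\la\cos(\theta_{x'}-\theta_{y'})\ra^{\rm XY}_{\widetilde\CD_R,\beta/M}\\
&\geq\la\cos(\theta_{x'}-\theta_{y'})\ra^{\rm Vil}_{\widetilde\CD_R,t/\ell}
=\la\cos(\theta_{x'}-\theta_{y'})\ra^{\rm Vil}_{\CD_R,t}.
\end{align*}
Letting $R\to\infty$, we get $\la\sigma_x\cdot\sigma_y\ra^{\rm f}_\beta\geq1-C_1t$. Since
$t\leq t_0$ is arbitrary, the theorem follows.
\end{proof}

\subsection{Vortex loops}
It remains to prove Proposition \ref{prop:villain}. If there were no vortices, then
$\theta_y-\theta_x$ would be the pairing of the gradient field with any unit flow from $x$
to $y$, and its variance would be controlled by (F3). The vortices form small closed
loops, as in the analysis on $\BZ^d$ in \cite{FS_82} and \cite{KK_86}, and we compensate
for each loop by correcting the flow near it. The corrected flow is random. To retain
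control of the variance, we let it depend only on an auxiliary set of marked squares. This
set contains the vortices, and is chosen so that conditioning on it preserves a Gaussian
bound.

Let $E_R$ be the edge set of $\CD_R$, and let $\Sigma_R$ be the set of squares whose four
edges are in $E_R$. For a real function $\theta$ on the vertices, let
$\nabla\theta(uv)=\theta_v-\theta_u$. Consider the closed subgroup
\[
\CG:=\{\nabla\theta+2\pi k:\ \theta\textrm{ real-valued},\ k\in\BZ^{E_R}\}
\subset\BR^{E_R}.
\]
Let $\eta\in\CG$ have density proportional to $e^{-\|\eta\|^2/(2t)}$ with respect to Haar
measure on $\CG$. By \eqref{eqn:villain}, the reduction of $\eta$ modulo $2\pi$ has the law
of the gradient of the Villain model on $\CD_R$. Thus, for any path $\gamma$ from $x$ to
$y$ in $\CD_R$,
\begin{equation}\label{eqn:path}
\la\cos(\theta_x-\theta_y)\ra^{\rm Vil}_{\CD_R,t}=\BE\big[\cos\big((\gamma,\eta)\big)\big].
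\end{equation}
The {\em vorticity} of a square $p\in\Sigma_R$ is the integer $m_p=d\eta(p)/(2\pi)$.

Define a symmetric matrix $Q$ by
\[
(\eta,Q\eta):=\frac1t\Big(\|\eta\|^2-\frac1{40}\sum_{p\in\Sigma_R}d\eta(p)^2\Big).
\]
By \eqref{eqn:dnorm} we have $(\eta,Q\eta)\geq\|\eta\|^2/(2t)$. With $b=\pi^2/(20t)$,
\[
e^{-\|\eta\|^2/(2t)}=e^{-(\eta,Q\eta)/2}\prod_{p\in\Sigma_R}e^{-bm_p^2}.
\]
Put $\epsilon_t=\sum_{m\neq0}e^{-bm^2}$, which tends to zero with $t$. We take $t_0\leq1$ so
small that $\epsilon_t\leq1/2$, and write $e^{-bm^2}=w_0(m)+w_1(m)$, where
\[
w_0(m):=(1-\epsilon_t){\bf 1}_{\{m=0\}},\qquad
w_1(m):=\epsilon_t{\bf 1}_{\{m=0\}}+e^{-bm^2}{\bf 1}_{\{m\neq0\}}.
\]
Both functions are non-negative, and $w_1\leq\epsilon_t$. By the choice of $\epsilon_t$,
both also have non-negative Fourier transforms. We couple $\eta$ with a random
$\omega\in\{0,1\}^{\Sigma_R}$ through the joint density proportional to
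\[
e^{-(\eta,Q\eta)/2}\prod_{p\in\Sigma_R}w_{\omega_p}(m_p).
\]
A square $p$ is {\em marked} if $\omega_p=1$. Unmarked squares have vorticity zero.

\begin{lemma}\label{lemma:marks}
For every $f\in\BR^{E_R}$ and every value of $\omega$,
\[
\BE[(f,\eta)^2\mid\omega]\leq2t\|f\|^2.
\]
Moreover, any $k$ given squares are all marked with probability at most $(4\epsilon_t)^k$.
\end{lemma}
\begin{proof}
We use a classical argument based on Poisson summation, see \cite{FP_78} and \cite{B_93}.
Let $\Pi(\eta)$ be a product over $p\in\Sigma_R$ of factors, each of which is $w_0(m_p)$,
$w_1(m_p)$ or $1$. Let $\mu$ be the probability measure on $\CG$ with density proportional
to $e^{-(\eta,Q\eta)/2}\Pi(\eta)$. Each factor is a positive definite function of $m_p$,
which is linear in $\eta$. So there is a finite positive measure $\nu$ on $\BR^{E_R}$ such
that $\Pi(\eta)=\int e^{i(\xi,\eta)}\dd\nu(\xi)$ for $\eta\in\CG$. For $a\in\BR^{E_R}$,
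Poisson summation gives
\[
\Psi(a):=\int_\CG e^{-(\eta-a,Q(\eta-a))/2}\,\Pi(\eta)\,\dd\eta
=c\int\sum_ke^{-(\xi+k,Q^{-1}(\xi+k))/2}\,e^{i(\xi+k,a)}\,\dd\nu(\xi),
\]
where $c>0$ and the sum is over the annihilator $\{k\in\BZ^{E_R}:\dive k=0\}$ of $\CG$.
Hence $\Psi(a)\leq\Psi(0)$. Completing the square, we get for all real $s$ that
\[
\mu\big(e^{s(f,\eta)}\big)=e^{s^2(f,Q^{-1}f)/2}\,\frac{\Psi(sQ^{-1}f)}{\Psi(0)}
\leq e^{s^2t\|f\|^2}.
\]
Expanding at $s=0$ yields
\begin{equation}\label{eqn:variance}
\mu\big((f,\eta)^2\big)\leq2t\|f\|^2.
\end{equation}
The conditional law of $\eta$ given $\omega$ is such a measure $\mu$, which proves the first
statement.

Now fix a square $p$, and condition on the marks of all other squares. Let $\mu$ have the
factor $1$ at $p$, and the factors prescribed by the marks elsewhere. Applying
\eqref{eqn:variance} to the boundary of $p$ gives
$\mu(m_p\neq0)\leq\mu(m_p^2)\leq2t/\pi^2\leq1/2$. The conditional probability that $p$ is
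marked is therefore at most
\[
\frac{\mu(w_1(m_p))}{\mu(w_0(m_p))}\leq\frac{\epsilon_t}{(1-\epsilon_t)/2}\leq4\epsilon_t,
\]
and the second statement follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:villain}]
Call two squares {\em adjacent} if they lie in a common cube, that is, if the corresponding
edges of the tiling share an endpoint. A {\em cluster} is a connected component of marked
squares. Each square is adjacent to ten others, so by Lemma \ref{lemma:marks},
\begin{equation}\label{eqn:clusters}
\BP(p\textrm{ lies in a cluster of at least }k\textrm{ squares})\leq(400\epsilon_t)^k.
\end{equation}
A cluster is {\em interior} if all squares adjacent to it belong to $\Sigma_R$.

Let $\CC$ be an interior cluster, viewed as a connected graph made of edges of the tiling.
The restriction of $m$ to $\CC$ is a divergence free flow. Indeed, if a cube has a face in
$\CC$, then all six of its faces are in $\Sigma_R$. The oriented sum of their vorticities is
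zero, and those faces which are not in $\CC$ are unmarked. Choose a spanning tree of $\CC$ by
some fixed rule. For each $p\in\CC$ outside the tree, let $z_p$ be the unit flow around the
cycle that $p$ forms with the tree, with $z_p(p)=1$. Then the restriction of $m$ to $\CC$
equals $\sum_pm_pz_p$, the sum being over these $p$. Use (F2) to write $z_p=d\phi_p$, again
by a fixed rule. Let $\CN$ be the set of all such $p$, over all interior clusters. Note that
$\CN$ and the forms $\phi_p$ depend only on $\omega$.

Let $f$ be the flow from $x$ to $y$ given by (F3), and let $\gamma$ be a path from $x$ to $y$.
By (F1), $f-\gamma=d^*S$ for a finitely supported $S$. None of $f,\gamma,S$ depends on $R$,
and we take $R$ so large that their supports are in $E_R$ and $\Sigma_R$. Let $\CE_R$ be the
event that every cluster meeting $\supp S$ is interior. If $400\epsilon_t<1$, then
\eqref{eqn:clusters} shows that $\BP(\CE_R)\to1$ as $R\to\infty$.

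On $\CE_R$, the $2$-forms $m$ and $\sum_{p\in\CN}m_pz_p$ agree on $\supp S$, and therefore
\[
(f-\gamma,\eta)=(S,d\eta)=2\pi\sum_{p\in\CN}m_p\,(S,d\phi_p)
=2\pi\sum_{p\in\CN}m_p\,(f-\gamma,\phi_p).
\]
Define the $2$-form $\alpha$ by $\alpha(p)=(f,\phi_p)$ for $p\in\CN$ and $\alpha(p)=0$
otherwise. The numbers $m_p$ and $(\gamma,\phi_p)$ are integers. So on $\CE_R$,
\begin{equation}\label{eqn:congruence}
(\gamma,\eta)\equiv(f,\eta)-(\alpha,d\eta)=(f-d^*\alpha,\eta)\pmod{2\pi}.
\end{equation}
Since $\alpha$ is a function of $\omega$, Lemma \ref{lemma:marks} and \eqref{eqn:dnorm} give
\begin{equation}\label{eqn:corrected}
\BE\big[(f-d^*\alpha,\eta)^2\big]\leq2t\,\BE\|f-d^*\alpha\|^2
\leq4t\big(\|f\|^2+20\,\BE\|\alpha\|^2\big).
\end{equation}

If $p\in\CN$ lies in a cluster of $k$ squares, then by (F2),
\[
\alpha(p)^2\leq(C_0k)^2\sum_{e:\,\dist(e,p)\leq C_0k}f(e)^2.
\]
At most $C_2^k$ squares are within distance $C_0k$ of a given edge, where $C_2$ is an absolute
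constant. Summing over $p$ and using \eqref{eqn:clusters}, we obtain
\[
\BE\|\alpha\|^2\leq\|f\|^2\sum_{k\geq1}(C_0k)^2(400C_2\epsilon_t)^k\leq\|f\|^2,
\]
provided that $t_0$ is a sufficiently small absolute constant. Finally, we combine
\eqref{eqn:path}, \eqref{eqn:congruence} and \eqref{eqn:corrected} with the inequality
$1-\cos u\leq u^2/2$ to get
\[
1-\la\cos(\theta_x-\theta_y)\ra^{\rm Vil}_{\CD_R,t}\leq42t\|f\|^2+2\BP(\CE_R^c).
\]
As $\|f\|^2\leq C_0$, the proposition follows with $C_1=42C_0$.
\end{proof}

\subsection{Free boundary conditions for general $n$}
Benjamini and Kozma \cite{BK_16} also asked whether, on $\BH^2$ with free boundary
conditions, the growth of the volume can beat the decay of the correlations at low
temperature. The conditioning of Section \ref{sec:XY} shows quickly that it does, for every
$n$.

\begin{proposition}\label{prop:susceptibility}
Let $n\geq2$, and let $G$ be a nonamenable graph of bounded degree. If $\beta$ is large
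enough, then for every $x\in V$,
\[
\sum_{y\in V}\liminf_{\Lambda\uparrow V}
\la\sigma_x\cdot\sigma_y\ra^{\rm f}_{\Lambda,\beta}=\infty.
\]
\end{proposition}
\begin{proof}
Use \eqref{eqn:polar} with $i=1$, and drop this index. The XY correlation across a single edge
with coupling $J$ is $\tau(J)=I_1(J)/I_0(J)$. This function increases to $1$, and
$\tau(J)\sim J/2$ as $J\to0$. Suppose that $\Lambda$ contains a shortest path $\gamma$ from $x$
to $y$. By rotation invariance and Ginibre's inequality,
\[
\la\sigma_x\cdot\sigma_y\ra^{\rm f}_{\Lambda,\beta}
=\frac n2\,\BE[r_xr_y\cos(\theta_x-\theta_y)]
\geq\BE\Big[r_xr_y\prod_{uv\in\gamma}\tau(\beta r_ur_v)\Big].
\]
Under the free measure each spin is uniform on the sphere. Thus every $r_v$ has the law of one
fixed variable $r$, for which $\BE|\log r|<\infty$. Moreover,
$\tau(\beta r_ur_v)\geq\tau(\beta r_u^2)\tau(\beta r_v^2)$. Jensen's inequality now gives
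\[
\la\sigma_x\cdot\sigma_y\ra^{\rm f}_{\Lambda,\beta}
\geq\exp\big(2\,\BE[\log r]+2\dist(x,y)\,\BE[\log\tau(\beta r^2)]\big).
\]
By dominated convergence, $\BE[\log\tau(\beta r^2)]\to0$ as $\beta\to\infty$. The balls of $G$
grow exponentially by \eqref{eqn:cheeger}, so the sum diverges for large $\beta$.
\end{proof}
\noindent
{\bf Remark:} Our two methods do not combine to give long-range order for $n\geq3$ under free
boundary conditions. In Section \ref{sec:wired}, the boundary supplies both the direction
${\bf e}$ and a common endpoint for the trees. With free boundary conditions neither is
available, and we have no control of the geometry of the set on which the conditional couplings
are weak.

\end{document}
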